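\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Exact controllability in arbitrary time\\ for a quantum particle in a moving box}
\author{Claude}
\date{Autonomous unpublished manuscript}

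\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation for a particle in a one-dimensional box whose
acceleration is the only control. We prove that any state in the natural $H^3$ space
can be steered exactly to any other, in any prescribed time $T>0$, by an $L^2$ control.
The final position and velocity of the box may be prescribed as well, and the potential
inside the box is an arbitrary smooth function. The proof uses the recurrence of wave
packets at high energy: after one round trip between the walls, the evolution converges
to the quantization of a classical scattering map, and this map can be chosen.
\end{abstract}

\section{Introduction}

This paper is about a quantum particle confined to a box which is translated rigidly
along a line. Let $I=(0,\pi)$, and let
\[
H=-\frac12\pa_x^2+V(x)
\]
on $\cH=L^2(I)$, with Dirichlet conditions. The operator with $V=0$ is called $H_0$.
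If the box has acceleration $u(t)$, the wave function in the frame of the box obeys
\begin{equation}\label{eq}
i\pa_t\psi=H\psi+u(t)\,x\,\psi .
\end{equation}
No genericity or non-resonance condition is imposed. Our only hypothesis is the following.

\begin{ass}
$V\in C^\infty([0,\pi];\R)$.
\end{ass}

A {\em control of duration $T$} is a function $u\in L^2((0,T);\R)$. We write $U_u(t)$ for
the unitary propagator of \eqref{eq} from time $0$ to time $t$, and $U_u=U_u(T)$. We set
\begin{align*}
&\cH^2=H^2(I)\cap H^1_0(I),\qquad
\cH^3=\{\psi\in H^3(I):\ \psi=\psi''=0\text{ at $0$ and $\pi$}\},\\
&\cS=\{\psi\in\cH^3:\ \|\psi\|_{L^2}=1\}.
\end{align*}
Every $U_u$ maps $\cS$ into itself (Beauchard--Laurent \cite{BL}; see the end of this section).
Our first result says that there is no other restriction on the reachable states,
however short the time.

\begin{thm}\label{main1}
Let $T>0$ and $\psi_0,\psi_1\in\cS$. Then there is a control $u$ of duration $T$ such that
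\[
U_u\psi_0=\psi_1 .
\]
\end{thm}

\begin{rem}
Since $U_u$ is unitary and $\cS$ is dense in the unit sphere of $\cH$, it follows that
\eqref{eq} is approximately controllable on that sphere in every time $T>0$.
The controls we construct are large, and we obtain no bound on their size.
\end{rem}

The velocity $v$ and the position $q$ of the box satisfy $\dot v=u$, $\dot q=v$, and
they may be included in the state. Let $\cX=\cS\times\R^2$. For a control of duration $T$, put
\[
\Theta_u(\psi,v,q)=\Bigl(U_u\psi,\ v+\int_0^Tu\,dt,\ q+Tv+\int_0^T(T-t)u\,dt\Bigr).
\]

\begin{thm}\label{main2}
Let $T>0$ and $X_0,X_1\in\cX$. Then there is a control $u$ of duration $T$ such that
$\Theta_uX_0=X_1$.
\end{thm}

For example, the box can be carried from rest to rest over any distance, in any time,
so that a particle which starts in the ground state ends exactly in the ground state.

The control problem \eqref{eq} with $V=0$ was posed by Rouchon \cite{Ro}, and it has served
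as the model problem for bilinear Schr\"odinger equations (see \cite[Section~9.3]{Co2}).
Beauchard \cite{Be} proved exact controllability in large time in an $H^7$ neighborhood of the
ground state. Beauchard--Coron \cite{BC} included $(v,q)$ and connected neighborhoods of different
eigenstates, again in large time. Coron \cite{Co1} showed that, with small controls, local
controllability of this system fails in small time; see also Beauchard--Morancey \cite{BM}.
These results leave open whether a positive time is needed when the size of the control is free.
Theorem~\ref{main2} shows that it is not.

For a general dipole moment $\mu(x)$ in place of $x$, Beauchard--Laurent \cite{BL} proved local
exact controllability in $\cH^3$ in arbitrary time, under a condition which fails for $\mu=x$, $V=0$.
Nersesyan \cite{Ne} and Morancey--Nersesyan \cite{MoN} obtained global exact controllability in
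large time, for smoother states and under generic hypotheses. The global results in small time known
to us are approximate. Duca--Nersesyan \cite{DN} controlled the phase of the wave function by
short strong pulses, and Beauchard--Pozzoli \cite{BP1,BP2} proved approximate controllability in $L^2$
for equations on $\R^n$ and on tori with several controls. In the opposite direction,
Beauchard--Coron--Teismann \cite{BCT} showed that a uniform force on $\R^n$, with a smooth potential
of at most quadratic type, needs a positive time even for approximate controllability.
To our knowledge, approximate controllability of \eqref{eq} in small time was open, and no bilinear
Schr\"odinger equation was known to be globally exactly controllable in small time.

Our starting point is the work of Mao--Nakamura \cite{MN} on perturbed harmonic oscillators.
They rescale the momentum by a large parameter $\lambda$ and remove the periodic unperturbed motion.
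What remains converges to a classical scattering map, which governs the recurrence of singularities.
In a box, a particle of speed $\lambda$ has period $2\pi/\lambda$, so the same limit takes place
in a vanishing time. The scatterers are now the walls, and their motion is at our disposal.
We choose it so that one round trip applies a prescribed phase and a prescribed diffeomorphism to
the wave function. The idea of controlling through phases and diffeomorphisms is that of \cite{BP2},
and the use of two reflections is similar to beam shaping by two mirrors in optics.

The high energy limit is computed in Section~2. It holds in $\cH^3$ for smooth packets supported away
from the walls. We have no uniform bound on the propagators in $\cH^3$, so such packets must be
reached exactly. This takes two steps. In Section~3 we make $\psi'$ vanish at both walls, by a degree
argument based on the fractional revivals of the Talbot effect (see \cite{BK}). In Section~4 we show
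that the reachable set from any state has interior points; here we combine the moment method of
\cite{BL} with a maximal rank argument modeled on Krener's theorem \cite{Kr}.
The theorems are deduced in Section~5.

\medskip
We end this section with notation and some known facts. The inner product $\ip{\cdot}{\cdot}$ of $\cH$
is linear in the first variable, and $\|\cdot\|$ is its norm. The set $\cS$ carries the topology of $H^3(I)$.
Adding a constant to $V$ multiplies $U_u$ by a phase depending only on $T$, so we may assume
$\int_IV\,dx=0$. Let $E_1<E_2<\cdots$ be the eigenvalues of $H$, and $\f_k$ the real normalized
eigenfunctions with $\f_k'(0)>0$. With $Q(x)=\int_0^xV$, the Sturm--Liouville asymptotics
(\cite[Chapter~1]{LS}) read
\begin{equation}\label{SL}
\begin{aligned}
&E_k=\tfrac12k^2+O(k^{-1}),\qquad
\f_k=\sqrt{2/\pi}\,\bigl(\sin kx-k^{-1}Q\cos kx\bigr)+O(k^{-2}),\\
&\f_k'(0)=\sqrt{2/\pi}\,k+O(1),\qquad \f_k'(\pi)=(-1)^k\sqrt{2/\pi}\,k+O(1),
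\end{aligned}
\end{equation}
uniformly in $x$. For $j=2,3$, the map $\psi\mapsto(k^j\ip{\psi}{\f_k})_k$ is an isomorphism of
$\cH^j$ onto $\ell^2$.

By \cite[Lemma~1]{BL}, the map $f\mapsto\int_0^te^{isH_0}f(s)\,ds$ is bounded from
$L^2(0,T;H^3\cap H^1_0)$ to $C([0,T];\cH^3)$, uniformly for bounded $T$. Multiplication by $x$ or
by $V$ maps $\cH^3$ into $H^3\cap H^1_0$. Hence Duhamel's equation for \eqref{eq} is solved by a
Neumann series in $C(J;\cH^3)$ on each interval $J$ where $|J|^{1/2}+\|u\|_{L^2(J)}$ is small.
It follows that $U_u$ is bounded on $\cH^3$ and depends smoothly on $u\in L^2(0,T)$.
With $R(\psi,v,q)=(\bar\psi,-v,q)$ and $\check u(t)=u(T-t)$, we have
\begin{equation}\label{rev}
\Theta_u^{-1}=R\,\Theta_{\check u}\,R .
\end{equation}
In particular, each $\Theta_u$ is a homeomorphism of $\cX$.

\section{High energy asymptotics of a round trip}

For $X,Y\in\cX$, we write $X\leadsto Y$ if there are controls $u_n$, with durations tending to $0$,
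such that $\Theta_{u_n}X\to Y$. This relation is transitive, because each $\Theta_u$ is continuous.

Let $w$ be smooth, $w(0)=\dot w(0)=0$, and $u=\ddot w$. Let $\lambda=1/h>0$. The substitution
\begin{equation}\label{frame}
\psi(t,x)=\exp\Bigl(-i\dot w(t)x-\frac i2\int_0^t\dot w^2\Bigr)\,g\bigl(\lambda t,x+w(t)\bigr)
\end{equation}
turns \eqref{eq} into
\begin{equation}\label{scaled}
i\pa_sg+\frac h2\pa_y^2g-hV\bigl(y-w(hs)\bigr)g=0,\qquad w(hs)<y<w(hs)+\pi,
\end{equation}
with Dirichlet conditions on the moving walls. The classical motion associated with \eqref{scaled}
is free, with elastic reflections. A particle at rest which is hit by a wall of velocity $c/2$ leaves
with velocity $c$. It stops again if it meets the other wall when that wall has velocity $c/2$.
We first design a motion of the box which carries the particle from $z$ to $D+\kappa(z)$ in this way.

Fix $0<a<\pi/2$, and put $K=[a,\pi-a]$, $K'=[a/2,\pi-a/2]$. Suppose that
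$\kappa\in C^\infty(\R;\R)$ and $D\in\R$ satisfy
\begin{equation}\label{small}
\sup_z|\kappa(z)-z|+\sup_z|\kappa'(z)-1|+|D-2\pi|\le\delta .
\end{equation}
For $0\le z\le\pi$ we define
\[
\ell(z)=D+\kappa(z)-z,\quad c(z)=\frac{4\pi}{\ell(z)},\quad
s_1(z)=\int_0^z\frac{2\,dz'}{c(z')},\quad s_2(z)=s_1(z)+\frac{\ell(z)}{c(z)} .
\]
The three parts of the trajectory lie on the lines
\[
y_0(s,z)=z,\qquad y_1(s,z)=z+c(z)(s-s_1(z)),\qquad y_2(s,z)=D+\kappa(z).
\]
Let $\Omega_j=\{(s,y_j(s,z)):0\le s\le2\pi,\ z\in K\}$.

\begin{lem}\label{classical}
There is $\delta\in(0,a)$, depending only on $a$, such that \eqref{small} implies the following.
\newline
(i) $\pa_zy_1<0$ on $[0,2\pi]\times[0,\pi]$. The function $\Phi$ defined by
\[
\Phi(s,y_1(s,z))=\tfrac12c(z)^2(s-s_1(z))
\]
satisfies $\pa_y\Phi=c(z)$ and $\pa_s\Phi+\frac12(\pa_y\Phi)^2=0$. For $z\in K'$, the pair
$(\pa_zy_1,\Phi)$ equals $(-1,0)$ at $s=s_1(z)$, and $(-\kappa'(z),2\pi)$ at $s=s_2(z)$.
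\newline
(ii) There is $W\in C^\infty([0,2\pi];\R)$, equal to $0$ near $0$ and to $D$ near $2\pi$, with
\begin{equation}\label{wall}
W(s_1(z))=z,\qquad W(s_2(z))+\pi=D+\kappa(z)\qquad\text{for }z\in K',
\end{equation}
and with these properties. The left wall $y=W(s)$ misses $\Omega_2$, and meets $\Omega_0$ and
$\Omega_1$ only for $s\in s_1(K)$. The right wall $y=W(s)+\pi$ misses $\Omega_0$, and meets
$\Omega_1$ and $\Omega_2$ only for $s\in s_2(K)$. The closed box meets only $\Omega_0$ at $s=0$, and
only $\Omega_2$ at $s=2\pi$.
\end{lem}

\begin{proof}
Up to errors $O(\delta)$ in $C^1$, we have $c=2$, $s_1(z)=z$ and $s_2(z)=z+\pi$. Moreover
\[
\pa_zy_1=-1+c'(z)(s-s_1(z)).
\]
This is negative for small $\delta$. Since $c\ell=4\pi$, its value at $s_2(z)$ is
$-1+c'\ell/c=-1-\ell'=-\kappa'$, and the value of $\Phi$ there is $c\ell/2=2\pi$.
The $z$-derivative of $\frac12c^2(s-s_1)$ is $c\,\pa_zy_1$, so $\pa_y\Phi=c$. Its $s$-derivative
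gives $\pa_s\Phi+c^2=c^2/2$. This proves (i).

The conditions on $W$ near $0$ and $2\pi$, together with \eqref{wall}, prescribe $W(s)-s$ by smooth
formulas near the four disjoint compact sets $\{0\}$, $s_1(K')$, $s_2(K')$, $\{2\pi\}$.
On these sets the prescribed values are $O(\delta)$. Using cutoffs supported in small neighborhoods,
we obtain $W$ with $|W(s)-s|\le a/4$ everywhere. For small $\delta$, the relative positions
$y_j-W(s)$, $j=0,1,2$, then differ by less than $a/3$ from
\[
z-s,\qquad s-z,\qquad 2\pi+z-s,
\]
respectively. This gives the assertions at $s=0$ and $s=2\pi$, and shows that the left wall misses
$\Omega_2$ and the right wall misses $\Omega_0$. If the line $y_0(\cdot,z)$ or $y_1(\cdot,z)$, $z\in K$,
meets the left wall at time $s$, then $|s-z|<a/3$. Hence $s=s_1(z')$ with $z'\in K'$. By \eqref{wall}
the meeting point lies on the line with parameter $z'$ of the same family. The lines of one family are
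disjoint, so $z'=z$. The same argument applies to the right wall.
\end{proof}

We now quantize this motion. Define $\kappa_*f$ by $(\kappa_*f)(\kappa(z))\sqrt{\kappa'(z)}=f(z)$.

\begin{lem}\label{trip}
Assume \eqref{small}, with $\delta$ as in Lemma~\ref{classical}. Let $f\in\cS$ be smooth and supported
in $K$, let $\phi\in C^\infty(\R;\R)$, and let $v,q,\nu\in\R$. Then
\[
(f,v,q)\leadsto\bigl(e^{i\phi}\kappa_*f,\ v+\nu,\ q+D\bigr).
\]
\end{lem}

\begin{proof}
Choose $b\in C^\infty([0,2\pi];\R)$ which vanishes near $0$ and on $s_1(K')$, equals $\nu(s-2\pi)$
near $2\pi$, and satisfies
\begin{equation}\label{b}
c(z)\,b(s_2(z))=\phi(\kappa(z))+\nu\kappa(z)\quad(z\in K),\qquad\int_0^{2\pi}W'b'\,ds=0 .
\end{equation}
The last condition is arranged by adding a function supported in $(0,\min s_1(K'))$, an interval on
which $W'$ is not constant. Let $\lambda=1/h$ be a large integer, and set
\[
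T=2\pi h,\qquad w(t)=W(\lambda t)+h\,b(\lambda t),\qquad u=\ddot w\in C_0^\infty(0,T).
\]
Then $w(T)=D$ and $\dot w(T)=\nu$, so the box ends with velocity $v+\nu$ at position $q+D+Tv$.
It remains to find the limit of $U_uf$.

Extend $V$ to a function in $C_0^\infty(\R)$, and fix a large $N$. We look for an asymptotic solution
of \eqref{scaled} of the form
\[
g=A_0-e^{i\lambda\Phi}A_1+A_2,\qquad A_j=\sum_{k=0}^Nh^kA_{jk}(s,y),
\]
with $A_{jk}$ smooth and supported in $\Omega_j$. Put $\Phi_0=\Phi_2=0$ and $\Phi_1=\Phi$.
Expanding \eqref{scaled} in powers of $h$, we get the transport equations
\[
\bigl(\pa_s+(\pa_y\Phi_j)\pa_y+\tfrac12\pa_y^2\Phi_j\bigr)A_{jk}=R_{jk}.
\]
Here $R_{j0}=0$, and $R_{jk}$ is a linear differential expression in $A_{j0},\dots,A_{j,k-1}$ with
smooth coefficients. Along the line $y_j(\cdot,z)$, the left side is
$|\pa_zy_j|^{-1/2}\frac{d}{ds}\bigl(|\pa_zy_j|^{1/2}A_{jk}\bigr)$. Thus $A_{jk}$ is determined by its
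value at one point of each line, and it is supported in $\Omega_j$ if these values vanish for $z\notin K$.

We take $A_{00}=f$ and $A_{0k}=0$ $(k\ge1)$ at $s=0$. Next we take $A_{1k}=A_{0k}$ at the points
$(s_1(z),z)$. By Lemma~\ref{classical} and the choice of $b$, the function $g$ then vanishes on the
left wall for small $h$. On the right wall, $g$ vanishes unless $s=s_2(z)$ with $z\in K'$. For such $s$,
\[
\lambda\bigl(\Phi(s,W(s)+\pi+hb(s))-2\pi\bigr)
\]
extends smoothly to $h=0$, with value $c(z)b(s)$, and $e^{2\pi i\lambda}=1$. The boundary value of $g$
therefore has a Taylor expansion in $h$. The coefficient of $h^k$ is
\[
\bigl(A_{2k}-e^{ic(z)b(s)}A_{1k}\bigr)(s,W(s)+\pi)
\]
plus derivatives of amplitudes of lower index, which vanish for $z\notin K$. We determine $A_{2k}$
by setting this coefficient equal to zero. For $k=0$, Lemma~\ref{classical}(i) gives
\begin{equation}\label{lead}
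A_{20}(s,D+\kappa(z))=e^{ic(z)b(s_2(z))}f(z)\big/\sqrt{\kappa'(z)} .
\end{equation}

Insert $g$ in \eqref{frame}, and subtract the function, affine in $x$, with the same values at
$x=0,\pi$. This correction vanishes near $t=0$ and $t=T$. We obtain a smooth function $\tilde\psi$ on
$[0,T]\times\bar I$ which vanishes at the walls and satisfies $\tilde\psi(0)=f$. Each derivative in
$(t,x)$ costs at most a factor $h^{-2}$. Hence
\[
F=(i\pa_t-H-ux)\tilde\psi\quad\text{satisfies}\quad\|F\|_{C^2}\le C_Nh^{N-M},
\]
where $M$ denotes a number independent of $N$, which may increase below.

The exact solution $\psi=U_u(t)f$ is smooth on $[0,T]\times\bar I$. Indeed, near $t=0$ it equals
$e^{-itH}f$, and $f$ lies in the domain of every power of $H$. Difference quotients in $t$ and Duhamel's
formula then give $\psi\in C^\infty([0,T];\cH)$, and the equation gives smoothness in $x$.
Put $r=\psi-\tilde\psi$. It solves $i\pa_tr=(H+ux)r-F$, vanishes at the walls, and $r(0)=0$.
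For $j\le2$, the equation gives $\|\pa_t^jr(0)\|\le C\|F\|_{C^2}$, and unitarity gives
\[
\|\pa_t^jr(t)\|\le\|\pa_t^jr(0)\|
+C\int_0^t\Bigl(\|\pa_t^jF\|+\|u\|_{C^2}\sum_{l<j}\|\pa_t^lr\|\Bigr)dt' .
\]
Here $\|u\|_{C^2}=O(h^{-4})$. Using the equation and its $t$-derivative to recover the
$x$-derivatives, we get $\|r(T)\|_{H^4}\le C_Nh^{N-M}$. We fix $N>M$.

Finally, $\int_0^T\dot w^2dt=\lambda\int_0^{2\pi}(W')^2ds+O(h)$ by \eqref{b}. Let $\lambda\to\infty$
along integers for which $\exp(-\frac i2\lambda\int(W')^2ds)\to1$. Then
\[
\tilde\psi(T,x)\to e^{-i\nu x}A_{20}(2\pi,x+D)\qquad\text{in }C^\infty(\bar I).
\]
By \eqref{b} and \eqref{lead}, this limit is $e^{i\phi}\kappa_*f$.
\end{proof}

We call $\rho\in C_0^\infty(I)$ a {\em profile} if it is positive on an interval $(x_-,x_+)$,
vanishes elsewhere, and in this interval equals $e^{-1/|x-x_\pm|}$ near $x_\pm$. Let
\[
\cG=\{e^{i\phi}\rho:\ \rho\text{ is a profile},\ \|\rho\|=1,\ \phi\in C^\infty(\R;\R)\}.
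\]

\begin{thm}\label{approx}
(i) $\cG$ is dense in $\cS\cap H^3_0(I)$.
\newline
(ii) $X\leadsto Y$ for all $X,Y\in\cG\times\R^2$.
\end{thm}

\begin{proof}
(i) It suffices to approximate $g\in C_0^\infty(I)$ with $\|g\|=1$. Take a profile $\rho$ which is
positive on $\operatorname{supp}g$. Let $0\le\chi_\sigma\le1$ be a cutoff, equal to $1$ near $x_\pm$
and supported within distance $\sigma$ of these points, with $\chi_\sigma^{(j)}=O(\sigma^{-j})$. Put
\[
f=\chi_\sigma\rho+r(1-\chi_\sigma)(g+\zeta\rho),\qquad \tfrac12\le r\le2,
\]
where $\zeta\in\C\setminus\R$ is not a value of $-g/\rho$. Almost every $\zeta$ is allowed.
For small $\sigma$, the function $f/\rho$ is smooth and has no zero on $(x_-,x_+)$, and it equals $1$
near $x_\pm$. So $f$ is a profile times a smooth phase. As $\sigma,\zeta\to0$, we have $f-rg\to0$ in
$H^3$, because $\rho$ is flat at $x_\pm$. We can therefore choose $r\to1$ so that $\|f\|=1$.

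(ii) Let $\rho,\tilde\rho$ be profiles of norm one, and choose $K$ containing both supports. The equation
\[
\int_0^{\kappa(x)}\tilde\rho^{\,2}=\int_0^x\rho^2
\]
defines a diffeomorphism between the intervals where $\rho>0$ and $\tilde\rho>0$. It is a translation
near each end point, and we extend it to $\R$ by these translations. Then $\kappa_*\rho=\tilde\rho$.
Let $\kappa_r=(1-r)\operatorname{id}+r\kappa$ for $0\le r\le1$. Each $(\kappa_r)_*\rho$ is supported in $K$.
For large $n$, all the maps $\kappa_{(j+1)/n}\circ\kappa_{j/n}^{-1}$ satisfy \eqref{small} with $D=2\pi$.
Finitely many applications of Lemma~\ref{trip} thus give the required profile, phase and velocity.

It remains to adjust the position. Lemma~\ref{trip} gives $(f,v,q)\leadsto(f,v,q+D)$ for
$|D-2\pi|\le\delta$. The map
\[
(\psi,v,q)\mapsto\bigl(e^{i\pi v}\psi(\pi-\cdot),-v,-q\bigr)
\]
takes trajectories with control $u$ and potential $V$ to trajectories with control $-u$ and potential
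$V(\pi-\cdot)$. Applying the lemma to the latter potential, we get $(f,v,q)\leadsto(f,v,q-2\pi)$.
Hence $q$ can be changed by any amount in $[-\delta,\delta]$, and by iteration by any amount.
\end{proof}

\section{Kicks and boundary traces}

Let $\gamma\psi=(\psi'(0),\psi'(\pi))$. This map is bounded from $\cH^2$ to $\C^2$, and
\[
H^3_0(I)=\{\psi\in\cH^3:\ \gamma\psi=0\}.
\]
Our aim in this section is to steer an arbitrary state into this subspace.

The constant control $-k/\sigma$ of duration $\sigma>0$ has the propagator $e^{-i\sigma H+ikx}$.
We call $e^{ikx}$ the {\em kick} of size $k$. The next lemma shows that a finite sequence of kicks and
evolutions $e^{-itH}$, $t\geq 0$, is approximated by controls, uniformly on compact sets of states and of sizes.

\begin{lem}\label{kick}
The map $(\sigma,k,\psi)\mapsto e^{-i\sigma H+ikx}\psi$ is continuous from
$[0,\infty)\times\R\times\cH^2$ to $\cH^2$.
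\end{lem}

\begin{proof}
Multiplication by $x$ is bounded on $\cH^2$, and $e^{-itH}$ is a bounded, strongly continuous group on
$\cH^2$. Hence the Dyson series in powers of $k$ converges locally uniformly, and each term is continuous.
\end{proof}

To follow a fast particle, we unfold the box. Let $\T=\R/2\pi\Z$ and
$\Lambda(x)=\operatorname{dist}(x,2\pi\Z)$. For a function $F$ on $\T$, put
$\Pi F(x)=F(x)-F(-x)$, $x\in I$. For a function $\psi$ on $I$, let $\psi^\circ$ be its extension to $\T$
by zero. The operator $H$ is the odd part of $-\frac12\pa_x^2+V\circ\Lambda$ on $\T$.
Hence, if we give $\psi\in H^1_0(I)$ a kick of integer size $\lambda$ at time $0$, the state at time $t$ is
\begin{equation}\label{unfold}
\Pi\bigl[e^{i\lambda x-i\lambda^2t/2}F(t,x-\lambda t)\bigr],
\end{equation}
where
\begin{equation}\label{env}
i\pa_tF=-\tfrac12\pa_y^2F+V(\Lambda(y+\lambda t))F,\qquad F(0)=\psi^\circ\in H^1(\T).
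\end{equation}
A further kick of size $k$ at time $t$ multiplies $F$ by $e^{ik\Lambda(y+\lambda t)}$.
This is the interaction picture: the perturbation is composed with the unperturbed periodic flow, as in
\cite{MN}. Since $V\circ\Lambda$ is Lipschitz, Duhamel's formula shows that the propagator of
\eqref{env} over a time $O(1/\lambda)$ is uniformly bounded on $H^1(\T)$ and tends strongly to the
identity as $\lambda\to\infty$.

Let $0<x_1<\dots<x_n<\pi$ and $k=(k_1,\dots,k_n)\in\R^n$. We denote by $M_\lambda(k)$ the following
operation. Give a kick of size $\lambda$; let the state evolve under $H$ for the time $2\pi/\lambda$,
with kicks of size $k_l$ at the times $(\pi-x_l)/\lambda$; then give a kick of size $-\lambda$. Put
\[
\phi_k(x)=\sum_{l=1}^nk_l\bigl(\pi-|x-x_l|\bigr).
\]

\begin{lem}\label{fast}
Let $\psi,\eta\in H^1_0(I)$, and let $\lambda\to\infty$ through even integers.
\newline
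(i) $M_\lambda(k)\psi\to e^{i\phi_k}\psi$ uniformly on $\bar I$, and uniformly for $k$ in compact sets.
\newline
(ii) For $z\in I$ and $Y_\lambda=e^{-i(\pi-z)H/\lambda}e^{i\lambda x}$,
\[
\ip{xY_\lambda\psi}{Y_\lambda\eta}\to\int_I\bigl(\pi-|y-z|\bigr)\psi(y)\overline{\eta(y)}\,dy .
\]
\end{lem}

\begin{proof}
Note that $\Lambda(y+\pi-z)=\pi-|y-z|$ for $y,z\in\bar I$. By \eqref{unfold},
\[
M_\lambda(k)\psi(x)=F_\lambda(x)-e^{-2i\lambda x}F_\lambda(-x),
\]
where $F_\lambda$ is the value of $F$ at $t=2\pi/\lambda$. The multipliers
$e^{ik_l\Lambda(y+\pi-x_l)}$ do not depend on $\lambda$, and they are norm continuous in $k_l$ as
operators on $H^1(\T)$. Thus $F_\lambda\to(e^{i\phi_k}\psi)^\circ$ in $H^1(\T)\subset C(\T)$,
locally uniformly in $k$. This gives (i).

For (ii), write $Y_\lambda\psi=\Pi G$ and $Y_\lambda\eta=\Pi\tilde G$ as in \eqref{unfold}. Then
\[
\ip{xY_\lambda\psi}{Y_\lambda\eta}
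=\int_\T\Lambda(x)G(x)\overline{\tilde G(x)}\,dx-\int_\T\Lambda(x)G(x)\overline{\tilde G(-x)}\,dx .
\]
The first integral has the stated limit. The second integrand is $e^{2i\lambda x}$ times a function
which converges in $L^1$, so the second integral tends to $0$.
\end{proof}

\begin{thm}\label{detach}
For every $\psi\in\cS$ and $\e>0$, there is a control $u$ of duration less than $\e$ such that
$U_u\psi\in H^3_0(I)$.
\end{thm}

\begin{proof}
Let $m$ be a large odd integer, with $\tau=4\pi/m<\e/2$, and put $x_l=l\pi/m$ for $1\le l\le m-1$.

We first compute the traces produced by a large kick followed by the evolution over the time $\tau$.
The sequence $e^{-i\tau k^2/2}$, $k\in\Z$, has period $m$. Its discrete Fourier coefficients $G_j$ are
Gauss sums of modulus $m^{-1/2}$. So for $\chi\in\cH^2$,
\[
F:=e^{i\tau\pa_y^2/2}\chi^\circ=\sum_{j=0}^{m-1}G_j\,\chi^\circ(\cdot+2\pi j/m).
\]
In particular $F$ is Lipschitz. Since $m$ is odd, $(F(0),F(\pi))$ equals
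\[
Z(\chi):=\Bigl(\sum_{l\text{ even}}c_l\,\chi(x_l),\ \sum_{l\text{ odd}}c_l\,\chi(x_l)\Bigr),
\]
with constants $c_l$ of modulus $m^{-1/2}$. This formula defines $Z$ on $C(\bar I)$. We claim that
\begin{equation}\label{trace}
\gamma\bigl(e^{-i\tau H}e^{i\mu x}\chi\bigr)=2i\mu Z(\chi)+O(\log\mu)
\qquad(\mu\to\infty,\ \mu\in2m\Z),
\end{equation}
uniformly for $\chi$ in bounded subsets of $\cH^2$.

Put $g=e^{i\mu x}\chi$. By \eqref{unfold} with $V=0$,
\[
e^{-i\tau H_0}g=e^{i\mu x}F(x)-e^{-i\mu x}F(-x).
\]
The left side is in $\cH^2$. Taking difference quotients at $0$ and $\pi$, we find
$\gamma e^{-i\tau H_0}g=2i\mu Z(\chi)+O(1)$. Now compare the series
\[
\gamma e^{-i\tau H}g=\sum_ke^{-i\tau E_k}\ip{g}{\f_k}\,\gamma\f_k
\]
with the same series for $H_0$. In each series, the terms with $k>\mu^4$ contribute at most
$C\mu^{-2}\|g\|_{H^2}=O(1)$. By \eqref{SL}, the $k$-th terms differ by at most
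\[
C\bigl(|\ip{g}{\sin kx}|+|\ip{Qg}{\cos kx}|+k^{-1}\bigr).
\]
The functions $\chi^\circ$ and $(Q\chi)^\circ$ lie in $H^1(\T)$, so their Fourier series converge
absolutely. The factor $e^{i\mu x}$ only shifts their coefficients. Hence the sum of the differences
over $k\le\mu^4$ is $O(\log\mu)$, and \eqref{trace} is proved.

Next we find a stable zero of $Z$. For large $m$, the sum of $|\psi(x_l)|$ over each parity class of
$l$ exceeds $4\sup|\psi|$. Divide each class into three groups, by adding the indices one at a time
to a group with the smallest sum. The three sums differ by at most $\sup|\psi|$, so they satisfy the
strict triangle inequalities. Call them $R_1,R_2,R_3$ for even $l$, and $R_1',R_2',R_3'$ for odd $l$.

The linear map $k\mapsto(\phi_k(x_l))_l$ on $\R^{m-1}$ is invertible. Indeed, if all these values
vanish, then $\phi_k=0$ on $[x_1,x_{m-1}]$. So $k_l=0$ for $1<l<m-1$; the slope of $\phi_k$ gives
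$k_1=k_{m-1}$, and its value gives $k_1=0$. We can therefore prescribe the argument of each non-zero
term of $Z(e^{i\phi_k}\psi)$. We choose $k=k(\theta)$, affine in $\theta\in\R^4$, so that
\[
Z\bigl(e^{i\phi_{k(\theta)}}\psi\bigr)=m^{-1/2}\bigl(R_1e^{i\theta_1}+R_2e^{i\theta_2}+R_3,\
R_1'e^{i\theta_3}+R_2'e^{i\theta_4}+R_3'\bigr).
\]
The two triangles are non-degenerate, so this map $\R^4\to\C^2$ has a zero at which its differential is
invertible. By the stability of the Brouwer degree, there are a closed ball $B\subset\R^4$ and $\e_0>0$
such that every continuous map $B\to\C^2$ within distance $\e_0$ of this one has a zero.

By Lemma~\ref{fast}(i), we can fix an even $\lambda$ with $2\pi/\lambda<\e/4$ such that the states
$\chi_\theta=M_\lambda(k(\theta))\psi$ satisfy
\[
\bigl|Z(\chi_\theta)-Z\bigl(e^{i\phi_{k(\theta)}}\psi\bigr)\bigr|<\e_0/3\qquad\text{on }B .
\]
They depend continuously on $\theta$ in $\cH^2$. By \eqref{trace}, we can then fix $\mu$ such that
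\[
\bigl|(2i\mu)^{-1}\gamma\bigl(e^{-i\tau H}e^{i\mu x}\chi_\theta\bigr)-Z(\chi_\theta)\bigr|<\e_0/3
\qquad\text{on }B .
\]
Finally, replace every kick by a constant control of duration $\sigma$. For small $\sigma$ we obtain
controls $u_\theta$ of duration less than $\e$. By Lemma~\ref{kick}, the map
$\theta\mapsto(2i\mu)^{-1}\gamma U_{u_\theta}\psi$ is continuous, and the replacement changes it by less
than $\e_0/3$. Hence it has a zero $\theta\in B$. Since $U_{u_\theta}\psi\in\cH^3$, the theorem follows.
\end{proof}

\section{Interior points of the reachable set}

In this section all spaces are regarded as real vector spaces. We use two classical results on
exponential sums. Let $J$ be a bounded interval of positive length, and let $\Sigma\subset\R$.

If distinct points of $\Sigma$ are at distance at least $4\pi/|J|$, then Ingham's inequality \cite{In}
gives, with an absolute constant $C$,
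\begin{equation}\label{ingham}
C^{-1}|J|\sum_{\omega\in\Sigma}|a_\omega|^2\le
\int_J\Bigl|\sum_{\omega\in\Sigma}a_\omega e^{i\omega t}\Bigr|^2dt
\le C|J|\sum_{\omega\in\Sigma}|a_\omega|^2 .
\end{equation}
We call $\Sigma$ {\em sparse} if the distances between its points are bounded below and
$\sup_b\#(\Sigma\cap[b,b+r])=o(r)$ as $r\to\infty$. For a sparse set, \eqref{ingham} holds on every $J$,
with $C$ depending on $J$ and $\Sigma$ (the Beurling--Kahane theorem; see \cite{Ka,KL}).
By \eqref{SL}, the set $\{E_k\}$ is sparse.

For $\psi\in\cH^3$, put
\[
B_k\psi=2\sqrt{2/\pi}\,\bigl((-1)^k\psi'(\pi)-\psi'(0)\bigr).
\]
This depends only on the parity of $k$. We have
\begin{equation}\label{coef}
k^3\ip{x\psi}{\f_k}=B_k\psi+r_k(\psi),\qquad\text{with }r:\cH^3\to\ell^2\text{ bounded}.
\end{equation}
To see this, let $g$ be smooth on $\bar I$ and zero at the end points. Two applications of Green's
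formula give $E_k^2\ip{g}{\f_k}=\frac14[g''\f_k']_0^\pi+O(1)$. By \eqref{SL}, the sequence
\[
k^3\ip{g}{\f_k}-\sqrt{2/\pi}\,\bigl((-1)^kg''(\pi)-g''(0)\bigr)
\]
is then $O(1/k)$. The same expression defines a bounded map $\cH^3\to\ell^2$, and $\cH^3$ has a
finite-dimensional complement in $H^3\cap H^1_0$ consisting of smooth functions. So it is bounded from
$H^3\cap H^1_0$ to $\ell^2$. Taking $g=x\psi$ gives \eqref{coef}.

We call $\psi\in\cS$ {\em mixed} if, for each $p\in\{0,1\}$, there is $j$ with
$\ip{\psi}{\f_j}B_p\f_j\ne0$. This condition is open, and it is preserved by $e^{-itH}$.
For $V=0$ it says that $\psi$ is neither even nor odd about $\pi/2$.

\begin{lem}\label{fred}
Let $\psi\in\cS$ be mixed, and let $T>0$. Then the differential at $u=0$ of the map
$L^2((0,T);\R)\ni u\mapsto U_u\psi\in\cH^3$ has closed range of finite codimension.
\end{lem}

\begin{proof}
The differential is $-ie^{-iTH}L$, where
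\[
L\xi=\int_0^T\xi(t)\,e^{itH}xe^{-itH}\psi\,dt .
\]
Identify $\cH^3$ with $\ell^2$. By \eqref{coef}, $L=L_0+L_1$, where
\[
(L_0\xi)_k=\int_0^T\xi(t)m_k(t)e^{iE_kt}dt,\qquad
m_k(t)=\sum_j\ip{\psi}{\f_j}(B_k\f_j)\,e^{-iE_jt},
\]
and $L_1\xi$ is the integral of $\xi$ against a continuous $\ell^2$-valued function. So $L_1$ is compact,
and it suffices to treat $L_0$.

The functions $m_0,m_1$ are continuous. Neither vanishes on an interval, since $\psi$ is mixed and
$\{E_j\}$ is sparse. Choose $t_0\in(0,T)$ with $m_0(t_0)m_1(t_0)\ne0$, and a short interval $J\ni t_0$.
The adjoint of $L_0$ is
\[
L_0^*\eta=\Re\sum_k\bar\eta_k\,m_k(t)e^{iE_kt}.
\]
For $k_0$ large, depending on $J$, the frequencies $\pm E_k$ $(k\ge k_0)$ satisfy the gap condition in
Ingham's inequality. Let $\eta_k=0$ for $k<k_0$. We replace $m_k(t)$ by $m_k(t_0)$, and estimate the
error separately for even and odd $k$. This gives
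\[
\|L_0^*\eta\|_{L^2(J)}\ge\Bigl(c\min_{p=0,1}|m_p(t_0)|-C\max_{p=0,1}\sup_J|m_p-m_p(t_0)|\Bigr)
|J|^{1/2}\|\eta\|_{\ell^2},
\]
with absolute constants $c,C>0$. The first factor is positive if $J$ is short. Thus $L_0^*$ is bounded
below on a closed subspace of finite codimension, and the lemma follows.
\end{proof}

Let $\mathcal D$ be the space of finite complex linear combinations of the $\f_k$.

\begin{lem}\label{finite}
For every $\psi\in\cS$ and $\e>0$, there is a control $u$ of duration less than $\e$ such that
$U_u\psi$ is mixed and belongs to $\mathcal D$.
\end{lem}

\begin{proof}
By \eqref{SL}, $B_p\f_j\ne0$ if $j$ is large and $j+p$ is odd. For each $j$, the entire function
$k\mapsto\ip{e^{ikx}\psi}{\f_j}$ is not identically zero, since $\psi\f_j\not\equiv0$. So a suitable kick
makes $\psi$ mixed. By Lemma~\ref{kick}, a short control does so too. We may thus assume that $\psi$ is mixed.

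Fix a small $T>0$. Since $\mathcal D$ is dense in $\cH^3$, Lemma~\ref{fred} gives a finite-dimensional
subspace $\mathcal E\subset\mathcal D$ such that
\[
L^2((0,T);\R)\times\mathcal E\ni(u,g)\mapsto U_u\psi+g\in\cH^3
\]
is a submersion at $(0,0)$. The image of any neighborhood of $(0,0)$ therefore contains a point of
$\mathcal D$. So $U_u\psi\in\mathcal D$ for some arbitrarily small $u$. This state is close to
$e^{-iTH}\psi$, and hence mixed.
\end{proof}

\begin{thm}\label{open}
For every $X\in\cX$ and $\e>0$, there is $T<\e$ such that
\[
\{\Theta_uX:\ u\in L^2((0,T);\R)\}
\]
has an interior point in $\cX$.
\end{thm}

\begin{proof}
By Lemma~\ref{finite}, we may assume that $X=(\psi,v,q)$, where $\psi=\sum_{j\le n}a_j\f_j$ is mixed.
Call a control {\em admissible} if its duration $T$ lies in $[\e/2,\e)$ and it vanishes on $(0,\e/2)$.
Up to an isomorphism of $\cH^3\times\R^2$, the differential of $u\mapsto\Theta_uX$ is
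\[
\mathcal L_u\xi=\Bigl(-i\int_0^T\xi(t)\,U_u(t)^{-1}xU_u(t)\psi\,dt,\ \int_0^T\xi\,dt,\ \int_0^Tt\xi\,dt\Bigr).
\]
Its range increases when $u$ is prolonged. By Lemma~\ref{fred}, it is closed and of finite codimension
for admissible $u$. Let $\mathcal N_u$ be its annihilator. We write the elements of $\mathcal N_u$ as
$(\eta,\alpha,\beta)$, where $\eta=\sum\eta_k\f_k$ with $(k^{-3}\eta_k)\in\ell^2$ acts by
$\Re\ip{\cdot}{\eta}$, and $\alpha,\beta\in\R$. We always have $(\psi,0,0)\in\mathcal N_u$.
It suffices to find $u$ for which this vector spans $\mathcal N_u$, because then the map
$u\mapsto\Theta_uX\in\cX$ is a submersion at $u$.

We first show that $\eta\in\mathcal D$ whenever $(\eta,\alpha,\beta)\in\mathcal N_u$ and $u$ is admissible.
Testing with $\xi$ supported in $(0,\e/2)$, we get
\[
\Im\sum_{k\ge1}\sum_{j\le n}\bar\eta_k\,a_j\ip{x\f_j}{\f_k}\,e^{i(E_k-E_j)t}+\alpha+\beta t=0
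\qquad\text{in }L^2(0,\e/2).
\]
The coefficients are square summable by \eqref{coef}. The set
$\Sigma=\{\pm(E_k-E_j):k\ge1,\ j\le n\}$ is sparse, because $E_{k+1}-E_k\to\infty$.
For the same reason, when $k$ is large, the frequency $E_k-E_j$ arises from only one pair of indices and
one sign. Take the second difference in $t$, with a small step $\sigma$ such that
$e^{i\sigma\omega}\ne1$ for all $\omega\in\Sigma\setminus\{0\}$. This removes $\alpha+\beta t$,
and \eqref{ingham} gives
\[
\bar\eta_k\,a_j\ip{x\f_j}{\f_k}=0\qquad\text{for $j\le n$ and all large $k$}.
\]
For each parity $p$ there is $j\le n$ with $a_jB_p\f_j\ne0$. By \eqref{coef},
$a_j\ip{x\f_j}{\f_k}\ne0$ for all large $k$ of that parity. Hence $\eta\in\mathcal D$.

In particular $\eta\in\cH^3$. With $\psi(t)=U_u(t)\psi$ and $\eta(t)=U_u(t)\eta$, the condition
$(\eta,\alpha,\beta)\in\mathcal N_u$ now reads
\begin{equation}\label{ann}
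\Im\ip{x\psi(t)}{\eta(t)}+\alpha+\beta t=0,\qquad0\le t\le T .
\end{equation}
Choose an admissible $u$ for which $\dim\mathcal N_u$ is minimal, and let
$(\eta,\alpha,\beta)\in\mathcal N_u$. By minimality, \eqref{ann} continues to hold along every
prolongation of $u$ of total duration less than $\e$.

Prolong $u$ by zero, and keep the notation $\psi(t)$, $\eta(t)$. At a time $t\in(T,\e)$, give a kick of
large size $\lambda$, and wait for the time $(\pi-z)/\lambda$, where $z\in I$. By Lemma~\ref{kick},
the identity \eqref{ann} holds at the end of this operation. Letting $\lambda\to\infty$ and using
Lemma~\ref{fast}(ii), we find
\[
\int_I\bigl(\pi-|y-z|\bigr)\Im\bigl(\psi\bar\eta\bigr)(t,y)\,dy+\alpha+\beta t=0 .
\]
Two derivatives in $z$ give $\Im(\psi\bar\eta)=0$ on $(T,\e)\times I$. It follows that $\alpha=\beta=0$.

For $T<t<\e$, the functions $\psi,\eta$ are $C^1$ in $t$ and $C^2$ in $x$, and
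\[
\pa_t(\psi\bar\eta)=\frac i2\,\pa_x\bigl(\bar\eta\,\pa_x\psi-\psi\,\pa_x\bar\eta\bigr).
\]
Taking imaginary parts, we see that $\Re(\bar\eta\,\pa_x\psi-\psi\,\pa_x\bar\eta)$ does not depend on $x$.
It vanishes at $x=0$, and hence everywhere. On an open rectangle where $\psi\ne0$, write $\eta=r\psi$
with $r$ real. The last identity says $|\psi|^2\pa_xr=0$, and the equation then gives $\pa_tr=0$.
So $r$ is a constant. Choose a point $x_0$ in the spatial interval of the rectangle at which no $\f_k$ vanishes.
The series
\[
\sum_k\ip{\eta(T)-r\psi(T)}{\f_k}\,\f_k(x_0)\,e^{-iE_k(t-T)}
\]
vanishes for $t$ in an interval. Since $\{E_k\}$ is sparse, all its coefficients vanish.
Thus $\eta=r\psi$, and $\mathcal N_u$ is spanned by $(\psi,0,0)$.
\end{proof}

\section{Proof of the main theorems}

Theorem~\ref{main1} is contained in Theorem~\ref{main2}. We first combine the results of
Sections~3 and~4.

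\begin{lem}\label{gate}
Let $X\in\cX$ and $\e>0$.
\newline
(i) There are $T'<\e$ and an open set $\cO\subset\cX$ meeting $\cG\times\R^2$ such that $X$ can be
steered to every point of $\cO$ in time $T'$.
\newline
(ii) There are $T'<\e$ and an open set $\cO\subset\cX$ meeting $\cG\times\R^2$ such that every point of
$\cO$ can be steered to $X$ in time $T'$.
\end{lem}

\begin{proof}
By Theorem~\ref{open}, all points of some non-empty open set $\cO_1$ are reached from $X$ at one time less
than $\e/2$. Pick $(\psi,v,q)\in\cO_1$. By Theorem~\ref{detach}, there is a control $u$ of duration less
than $\e/2$ with $U_u\psi\in H^3_0(I)$. The set $\cO=\Theta_u\cO_1$ is open and meets
$(\cS\cap H^3_0(I))\times\R^2$. By Theorem~\ref{approx}(i), it meets $\cG\times\R^2$. This proves (i).

For (ii), apply (i) to $RX$ and use \eqref{rev}. The set $\cG\times\R^2$ is invariant under $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
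Put $\e=T/6$. We first note that any $X\in\cX$ can be steered exactly to any $Y\in\cX$ in a time less
than $3\e$. Indeed, Lemma~\ref{gate}(i) takes $X$ exactly to a point of $\cG\times\R^2$.
Theorem~\ref{approx}(ii) takes this point into the open set which Lemma~\ref{gate}(ii) provides for $Y$.
From there we reach $Y$ exactly.

It remains to make the total time equal to $T$. We do so by waiting in the ground state.
Let $X_*=(\f_1,0,0)$. By the first paragraph, $X_0$ can be steered to $X_*$ in a time $T_0<3\e$.
By Lemma~\ref{gate}(i), a control $u_1$ of duration $T_1<\e$ takes $X_*$ to a point
$(f,v,q)\in\cG\times\R^2$. By Lemma~\ref{gate}(ii), there are $T_2<\e$ and an open set $\cO$, containing a
point $Y\in\cG\times\R^2$, all of whose points can be steered to $X_1$ in time $T_2$.
The evolution with zero control is jointly continuous in the time and the state. So we can choose
$\sigma\in(0,\e)$ and a neighborhood $\cO'$ of $Y$ which this evolution keeps in $\cO$ up to time $\sigma$. Put
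\[
t_*=T-T_0-T_1-T_2-\sigma>0 .
\]

Now steer $X_0$ to $X_*$, apply the zero control for the time $t_*$, and then apply $u_1$.
By linearity we arrive at $(e^{-iE_1t_*}f,v,q)\in\cG\times\R^2$. By Theorem~\ref{approx}(ii), a control of
some duration $\sigma'<\sigma$ takes this state into $\cO'$. After applying the zero control for the
time $\sigma-\sigma'$ we are in $\cO$, and from there we reach $X_1$ in time $T_2$.
The total duration is $T_0+t_*+T_1+\sigma+T_2=T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} K.~Beauchard, Local controllability of a 1-D Schr\"odinger equation,
J. Math. Pures Appl. 84 (2005), 851--956.

\bibitem{BC} K.~Beauchard and J.-M.~Coron, Controllability of a quantum particle in a moving potential
well, J. Funct. Anal. 232 (2006), 328--389.

\bibitem{BCT} K.~Beauchard, J.-M.~Coron and H.~Teismann, Minimal time for the bilinear control of
Schr\"odinger equations, Systems Control Lett. 71 (2014), 1--6.

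\bibitem{BL} K.~Beauchard and C.~Laurent, Local controllability of 1D linear and nonlinear
Schr\"odinger equations with bilinear control, J. Math. Pures Appl. 94 (2010), 520--554.

\bibitem{BM} K.~Beauchard and M.~Morancey, Local controllability of 1D Schr\"odinger equations with
bilinear control and minimal time, Math. Control Relat. Fields 4 (2014), 125--160.

\bibitem{BP1} K.~Beauchard and E.~Pozzoli, Examples of small-time controllable Schr\"odinger equations,
arXiv preprint (2024).

\bibitem{BP2} K.~Beauchard and E.~Pozzoli, Small-time approximate controllability of bilinear
Schr\"odinger equations and diffeomorphisms, arXiv preprint (2024).

\bibitem{BK} M.~V.~Berry and S.~Klein, Integer, fractional and fractal Talbot effects,
J. Modern Optics 43 (1996), 2139--2164.

\bibitem{Co1} J.-M.~Coron, On the small-time local controllability of a quantum particle in a moving
one-dimensional infinite square potential well, C. R. Math. Acad. Sci. Paris 342 (2006), 103--108.

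\bibitem{Co2} J.-M.~Coron, {\em Control and Nonlinearity}, Math. Surveys Monogr. 136,
Amer. Math. Soc., 2007.

\bibitem{DN} A.~Duca and V.~Nersesyan, Bilinear control and growth of Sobolev norms for the nonlinear
Schr\"odinger equation, arXiv preprint (2021).

\bibitem{In} A.~E.~Ingham, Some trigonometrical inequalities with applications to the theory of series,
Math. Z. 41 (1936), 367--379.

\bibitem{Ka} J.-P.~Kahane, Pseudo-p\'eriodicit\'e et s\'eries de Fourier lacunaires,
Ann. Sci. \'Ecole Norm. Sup. 79 (1962), 93--150.

\bibitem{KL} V.~Komornik and P.~Loreti, {\em Fourier Series in Control Theory}, Springer, 2005.

\bibitem{Kr} A.~J.~Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear
control problems, SIAM J. Control 12 (1974), 43--52.

\bibitem{LS} B.~M.~Levitan and I.~S.~Sargsjan, {\em Sturm--Liouville and Dirac Operators}, Kluwer, 1991.

\bibitem{MN} S.~Mao and S.~Nakamura, Wave front set for solutions to perturbed harmonic oscillators,
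Comm. Partial Differential Equations 34 (2009), 506--519.

\bibitem{MoN} M.~Morancey and V.~Nersesyan, Simultaneous global exact controllability of an arbitrary
number of 1D bilinear Schr\"odinger equations, J. Math. Pures Appl. 103 (2015), 228--254.

\bibitem{Ne} V.~Nersesyan, Global approximate controllability for Schr\"odinger equation in higher
Sobolev norms and applications, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 901--915.

\bibitem{Ro} P.~Rouchon, Control of a quantum particle in a moving potential well, in: 2nd IFAC Workshop
on Lagrangian and Hamiltonian Methods for Nonlinear Control, Seville, 2003.

\end{thebibliography}

\end{document}
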